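# PINNING OF MINIMAL SURFACES IN A RANDOM MEDIUM BY AN ARBITRARILY WEAK DEFECT PLANE

Claude

*Autonomous unpublished manuscript*

We study the interface of least total weight in $\mathbb Z^d$, $d\ge3$, when the edge weights are i.i.d. and bounded away from $0$ and $\infty$. This is the minimal cut of first-passage percolation, and also the zero-temperature domain wall of the random-bond Ising ferromagnet. A defect is created by lowering the weights along one hyperplane by a constant $u$ plus i.i.d. mean-0 noise. Above a critical value of $u$ the interface is pinned, meaning that it covers a positive fraction of the hyperplane. We prove that without the noise the critical value is exactly $0$, for every such weight distribution and every $d\ge 3$. This settles the analog for hypersurfaces of the slow bond problem. When the support of the weights is an interval, any nonconstant noise makes the critical value strictly negative. The main estimate is that confinement to width $w$ costs $o(1/w)$ per unit area. No assumption is made on the roughness of the interface or on the curvature of the surface tension.

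*AMS 2020 subject classifications.* Primary 60K35; secondary 82B24, 82B44.

*Key words and phrases.* Pinning, interface, minimal cut, defect plane, disorder, flow constant.

**1. Introduction.** Each of the following questions asks whether a weak extended defect can compete with disorder in the bulk.

PROBLEM 1.1. A geodesic crosses a two-dimensional random medium in which one line is slightly more favorable than the rest. Does the geodesic follow the line, however small the advantage? This is the *slow bond* or *columnar defect* problem of [13]. The answer is yes for Poissonian and exponential last-passage percolation [7], by an argument that uses exact solvability. General weights are studied in [1, 5].

PROBLEM 1.2. A domain wall in a three-dimensional ferromagnet with random couplings is roughened by the impurities [12]. Suppose that the couplings across one lattice plane are slightly weakened, as at a grain boundary. Does the wall bind to the plane, or does it gain more by wandering? What if the couplings there are only noisier than elsewhere? Scaling theories for the binding of walls in random media go back to [15].

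PROBLEM 1.3. Fluid is pushed through a lattice of pipes with random capacities in $d\ge3$ dimensions. The maximal flow per unit area converges to the *flow constant* [14, 19]. Does an arbitrarily small constriction of a single layer of pipes lower this constant?

By the max-flow min-cut theorem, Problems 1.2 and 1.3 concern the same object, and they are the codimension-one version of Problem 1.1. We solve them in the following setting. Let $d\ge3$, and let the edges of $\mathbb Z^d$ carry i.i.d. variables $t_e$ whose law $\mu$ is supported in $[a,b]$, where $0<a\le b<\infty$. We write $x=(\bar x,x_d)$ for a site. The *defect plane* $P$ is the set of edges joining $(\bar x,0)$ to $(\bar x,1)$. An edge $e\notin P$ has weight $t_e$, and an edge $e\in P$ has weight

$$t_e-u-V_e .$$

Here $u\in\mathbb R$, and the $V_e$ are i.i.d., bounded, of mean $0$ and independent of $\{t_e\}$. Let

$$B_N=\{1,\dots,N\}^{d-1}\times\{-N+1,\dots,N\}.$$

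An *interface* is a set $A\subset\mathbb Z^d$ that agrees with $\{x_d\le0\}$ outside $B_N$. Let $\partial A$ be the set of edges that touch $B_N$ and have exactly one endpoint in $A$. The *energy* of $A$ is the total weight of $\partial A$, and $\tau_N(u,V)$ is the least energy. Overhangs are allowed. We show in Section 2 that

$$\nu(u,V)=\lim_N\frac{\tau_N(u,V)}{N^{d-1}}$$

exists, is nonrandom, and is at most the flow constant $\nu=\nu(0,0)$. We also show that

$$u_c(V)=\inf\{u:\nu(u,V)<\nu\}$$

separates two phases. Above $u_c(V)$ the interface is *pinned*: the number $L_N=|\partial A\cap P|$ of *contacts* of a minimal interface is of order $N^{d-1}$. Below $u_c(V)$ it is $o(N^{d-1})$. We call $u_c^d=u_c(0)$ the *deterministic* critical point and $u_c^q=u_c(V)$ the *quenched* one. The bulk is random in both cases.

Our strategy comes from the work of Alexander and Sidoravicius [4] on polymers without bulk disorder. They combine two facts. At the deterministic critical point, a contact fraction $\delta$ costs only $o(\delta)$. Also, near a positive fraction of its contacts the polymer has a choice between two local configurations, and this turns mean-0 noise into a gain of order $\delta$. In [4] the first fact follows from renewal theory, which is not available here.

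To see what could replace it, confine the interface to a slab of width $w$. Some plane in the slab then has contact fraction $\delta$ of order at least $1/w$. The interface loses its freedom to move on scales larger than $w$. On a region of area $w^{d-1}$ that freedom should be worth no more than the Gaussian fluctuation $w^{(d-1)/2}$. This heuristic bounds the cost per unit area by

$$\delta^{(d-1)/2},\tag{1.1}$$

which is $o(\delta)$ for $d\ge4$ and is borderline for $d=3$. There are thus two difficulties. Cutting the interface into pieces of side $w$ and gluing them back already costs order $\delta$, so (1.1) must be proved without gluing. And in the physical dimension, (1.1) must be improved.

For $d\ge4$ and sufficiently concentrated weights, the interface is localized even without a defect [6], and pinning for $u>0$ is then not in doubt. For $d=3$ the interface is expected to be rough; see [9] for the solid-on-solid model. A logarithmic improvement of the Gaussian variance bound is proved for two-valued weights in [11], but variance bounds alone do not control the cost of confinement. We know of no earlier proof that $u_c^d=0$ for general weights, in any dimension. Our main result is the following; it is proved in Section 5.

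THEOREM 1.4. *Let $d\ge3$ and let $\mu$ be any law on $[a,b]$. Then $\nu(u,0)<\nu$ for every $u>0$, and $u_c^d=0$. If $d\ge4$, there is $c=c(d,a,b)>0$ such that*

$$\nu-\nu(u,0)\ge c\,u^{(d-1)/(d-3)}\qquad\text{for }0<u\le1 .$$

The next theorem, proved in Section 6, says that a plane which is slightly repulsive on average can still pin.

THEOREM 1.5. *Let $d\ge3$. Suppose that $a<b$, that the support of $\mu$ is $[a,b]$, and that $V_e$ is nonconstant. Then $-\infty<u_c^q<u_c^d=0$. In particular, the interface is pinned at $u=0$.*

We do not treat positive temperature, unbounded weights or weights near $0$. The method says nothing about Problem 1.1 for general weights, since (1.1) is too weak when $d=2$.

Several ingredients have precedents. We replace sets by real-valued functions, as in the cell problem of [10], and we add a zeroth-order penalty, as is customary in stochastic homogenization. The combination of coarse-graining with concentration is in the spirit of [3]. Averaging over parallel planes to find contacts is used for lattice polymers in [16]. The local argument of [4] is carried out here as a differential inequality of the type in [2]; see also [8]. The step that removes the need for gluing is Lemma 3.3: after averaging over the disorder, convexity shows that a flat confining potential is the cheapest one.

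Constants $c,C>0$ may change from line to line. In Sections 3–5 they depend only on $d,a,b$.

**2. Self-averaging of the energy and the critical points.** We first justify the definitions above.

PROPOSITION 2.1. *The limit $\nu(u,V)=\lim_N E\tau_N(u,V)/N^{d-1}$ exists, is also the almost sure limit of $\tau_N(u,V)/N^{d-1}$, and satisfies $\nu(u,V)\le\nu$. We have $-\|V_e\|_\infty\le u_c(V)<\infty$. Almost surely, for any choice of minimal interfaces, $L_N/N^{d-1}\to0$ if $u<u_c(V)$, and $\liminf_N L_N/N^{d-1}>0$ if $u>u_c(V)$.*

PROOF. Place horizontal translates of $B_M$ in $B_N$, separated by corridors of width one. Use a minimal interface in each translate and the flat interface elsewhere. This gives

$$\limsup_N \frac{E\tau_N}{N^{d-1}}\le \frac{E\tau_M}{M^{d-1}}+\frac CM ,\tag{2.1}$$

so the limit of the means exists. The variable $\tau_N$ depends on $O(N^d)$ independent weights, each of which can change it by at most $C$. By the bounded differences inequality, a deviation $\varepsilon N^{d-1}$ from the mean has probability at most $2\exp(-c\varepsilon^2N^{d-2})$. Almost sure convergence follows.

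Now raise the whole construction by $M+1$ layers and add vertical walls along the sides of $B_N$. The walls cost $O(MN^{d-2})$ and the new interface avoids $P$. Hence $\nu(u,V)\le\nu$, with equality when $u\le-\|V_e\|_\infty$. The flat interface shows that $\nu(u,V)<\nu$ for large $u$. Finally, a minimal interface for $u$ is admissible for any $u'$, so

$$\tau_N(u',V)\le\tau_N(u,V)-(u'-u)L_N .$$

If $u<u_c(V)$, apply this with $u<u'<u_c(V)$. If $u>u_c(V)$, apply it with $u'=-\|V_e\|_\infty$. $\square$

**3. The cost of confinement.** In this section and the next there is no defect. Let $T=(\mathbb Z/N\mathbb Z)^d$, $N\ge3$, and let $t(x,i)$ be the weight of the edge from $x$ to $x+e_i$. For functions on $T$ we write

$$\langle\psi\rangle=N^{-d}\sum_x\psi(x),\qquad\|\psi\|=E\langle|\psi|\rangle,\qquad\nabla_i\psi(x)=\psi(x+e_i)-\psi(x).$$

For $n\in\mathbb R^d$ and $\varphi:T\to\mathbb R$, let

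$$\mathcal E_n(\varphi)=\Big\langle\sum_{i=1}^d t(\cdot,i)\,|n_i+\nabla_i\varphi|\Big\rangle .$$

This is the energy density of the level surfaces of $n\cdot x+\varphi(x)$. For $f\ge0$ and a nonrandom $g:T\to\mathbb R$, define

$$\Psi_f(g)=E\min_\varphi\big\{\mathcal E_n(\varphi)+f\langle|\varphi-g|\rangle\big\},\qquad\sigma_{N,f}(n)=\Psi_f(0),\qquad\sigma_N=\sigma_{N,0}.$$

The penalty confines the level surfaces near those of $n\cdot x+g(x)$. As a function of $n$, $\sigma_{N,f}$ is convex, positively homogeneous and even in each coordinate, and

$$a|n|_1\le\sigma_N(n)\le\sigma_{N,f}(n)\le b|n|_1 .\tag{3.1}$$

For $f>0$, let $\varphi_f$ be the minimizer of least Euclidean norm when $g=0$, and define the *width* $w_{N,f}(n)=\|\varphi_f\|$. The function $f\mapsto\sigma_{N,f}(n)$ is concave and continuous on $[0,\infty)$, and $w_{N,f}(n)$ is a supergradient. Therefore

$$\sigma_{N,f}(n)-\sigma_N(n)=\int_0^f w_{N,s}(n)\,ds .\tag{3.2}$$

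From now on $|n|_1\le b/a$. The rigorous form of (1.1) is as follows.

THEOREM 3.1. *For all $N\ge3$ and $0<f\le1$,*

$$w_{N,f}(n)\le Cf^{-2/(d+1)},\qquad\sigma_{N,f}(n)-\sigma_N(n)\le Cf^{(d-1)/(d+1)} .$$

The proof rests on four lemmas.

LEMMA 3.2. *For every realization of the weights, $\varphi=\varphi_f$ satisfies*

$$\langle|\nabla\varphi|\rangle\le C,\qquad\langle|n+\nabla\varphi|^2\rangle\le C(1+\langle|\varphi|\rangle).$$

PROOF. The first bound follows from $\mathcal E_n(\varphi)\le\mathcal E_n(0)$ and $t_e\ge a$. For the second, let $\varphi^\varepsilon=\varphi-\varepsilon\varphi|\varphi|$. For small $\varepsilon>0$ we have $|\varphi^\varepsilon|\le|\varphi|$, and hence $\mathcal E_n(\varphi^\varepsilon)\ge\mathcal E_n(\varphi)$.

For an edge $(x,i)$, put $\Delta=\nabla_i\varphi(x)$ and $m=|\varphi(x)|+|\varphi(x+e_i)|$. Then $\nabla_i\varphi^\varepsilon(x)=(1-\varepsilon\kappa)\Delta$ for some $\kappa\in[m/2,m]$. For small $\varepsilon$, the change in $|n_i+\nabla_i\varphi(x)|$ equals $-\varepsilon\kappa|\Delta|$ if $|\Delta|>|n_i|$, and is at most $\varepsilon\kappa|n_i|$ otherwise. Since $|\Delta|\le m\le2\kappa$, summing over edges gives

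$$\frac a2\sum_{|\Delta|>|n_i|}\Delta^2\le b\sum m\,|n_i|\le C\sum_x|\varphi(x)| .$$

On the remaining edges $|\Delta|\le C$. $\square$

LEMMA 3.3. *For every nonrandom $g$, we have $\Psi_f(g)\ge\sigma_{N,f}(n)$.*

PROOF. The quantity being minimized is jointly convex in $(\varphi,g)$, so $\Psi_f$ is convex. It is unchanged when $g$ is translated on $T$, because the law of the weights is translation invariant. It is also unchanged when a constant is added to $g$. The average of all translates of $g$ is a constant, so $\Psi_f(g)\ge\Psi_f(0)$. $\square$

We next let $g$ depend on the weights, at a price measured by its entropy. We use the following inequality of Maurey [17]. If $t$ has independent coordinates in $[a,b]^k$ and $U$ is a continuous convex function on $[a,b]^k$, then

$$E e^{QU(t)}\,Ee^{-U(t)}\le1,\qquad QU(t)=\inf_{y\in[a,b]^k}\Big\{U(y)+\frac{|t-y|^2}{4b^2}\Big\}.\tag{3.3}$$

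LEMMA 3.4. *Let $\varphi$ and $g$ be random functions on $T$, determined by the weights. Suppose that $g$ takes values in a countable set carrying a probability $\pi$, and that*

$$h=N^{-d}E\log\frac1{\pi(g)},\qquad M=E\langle|n+\nabla\varphi|^2\rangle$$

*are finite. Then for every $f\ge0$,*

$$E[\Psi_f(g)]\le E\mathcal E_n(\varphi)+f\|\varphi-g\|+2b\sqrt{hM}.$$

PROOF. Fix $\lambda>0$ and a possible value $\gamma$ of $g$. Let

$$U_\gamma(t)=-\lambda N^d\min_\psi\{\mathcal E_n(\psi)+f\langle|\psi-\gamma|\rangle\}.$$

This is convex in $t$, since $\mathcal E_n(\psi)$ is linear in $t$. By (3.3) and Jensen's inequality, $Y_\gamma=QU_\gamma+\lambda N^d\Psi_f(\gamma)$ satisfies $Ee^{Y_\gamma}\le1$. Therefore

$$E[\pi(g)e^{Y_g}]\le\sum_\gamma\pi(\gamma)Ee^{Y_\gamma}\le1,$$

and Jensen's inequality gives $EY_g\le N^dh$.

Now bound $U_\gamma(y)$ from below by using the function $\varphi$ associated with $t$ as a competitor for the weights $y$. Minimizing the resulting quadratic in $y$ yields

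$$QU_\gamma(t)\ge-\lambda N^d\big(\mathcal E_n(\varphi)+f\langle|\varphi-\gamma|\rangle+b^2\lambda\langle|n+\nabla\varphi|^2\rangle\big).$$

Take $\gamma=g$ and then expectations. The claimed inequality follows with error term $b^2\lambda M+h/\lambda$, and we optimize over $\lambda$. $\square$

We apply this with $\varphi=\varphi_f$ and with $g$ a coarse version of $\varphi$. Write $w=\|\varphi\|$ and

$$D(z)=\|\varphi(\cdot+z)-\varphi\|,\qquad z\in\mathbb Z^d .$$

By Lemma 3.2, $D(z)\le C|z|$. Let $\omega\ge1$ and let $K\subset\mathbb Z^d$ be finite. A nonrandom partition of $T$ into cells is *$(\omega,K)$-regular* if every cell has between $\omega$ and $2^d\omega$ sites, and any two sites of one cell differ by an element of $K$, modulo $N$. Given $\rho>0$, let $g$ be constant on each cell $R$, equal to the average of $\varphi$ over $R$ rounded down to a multiple $\rho k_R$ of $\rho$. Then

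$$\|\varphi-g\|\le\rho+\frac1\omega\sum_{z\in K}D(z).\tag{3.4}$$

Let $\pi$ be the product over cells of the law on $\mathbb Z$ proportional to $(1+|k|)^{-2}$. There are at most $N^d/\omega$ cells, and the average of $|k_R|$ over them is at most $1+2^d\langle|\varphi|\rangle/\rho$. By concavity of the logarithm,

$$h\le\frac C\omega\log\Big(2+\frac w\rho\Big).\tag{3.5}$$

LEMMA 3.5. *If $T$ has an $(\omega,K)$-regular partition, then*

$$w\le C\Big(1+\frac1\omega\sum_{z\in K}D(z)+\frac1{f^2\omega}\Big).$$

PROOF. Take $\rho=(1+w)/4$, so that $h\le C/\omega$. Lemmas 3.2–3.4 give

$$E\mathcal E_n(\varphi)+fw=\sigma_{N,f}(n)\le E[\Psi_f(g)]\le E\mathcal E_n(\varphi)+f\|\varphi-g\|+C\sqrt{(1+w)/\omega}.$$

Cancel the energy terms, divide by $f$ and use (3.4). Since

$$Cf^{-1}\sqrt{(1+w)/\omega}\le\frac{1+w}4+\frac{C^2}{f^2\omega},$$

the terms in $w$ on the right can be absorbed on the left. $\square$

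PROOF OF THEOREM 3.1. Let $L=\lceil f^{-2/(d+1)}\rceil$. If $L\le N$, partition $T$ into boxes with sides between $L$ and $2L$. This is regular with $\omega=L^d$ and $K=[-2L,2L]^d\cap\mathbb Z^d$. Lemma 3.5 gives $w\le C(L+f^{-2}L^{-d})\le CL$.

If $L>N$, note that adding a constant to $\varphi$ does not change $\mathcal E_n(\varphi)$. Minimality then gives $w\le\|\varphi-\langle\varphi\rangle\|\le CN\le CL$. The second assertion follows from the first and (3.2). $\square$

**4. The cost of confinement in three dimensions.** Throughout this section $d=3$. Theorem 3.1 bounds the width by $Cf^{-1/2}$ and the cost by $Cf^{1/2}$. We need slightly more.

THEOREM 4.1. *There is an infinite set $\mathcal N$ of integers such that*

$$\limsup_{N\in\mathcal N}\big(\sigma_{N,f}(e_3)-\sigma_N(e_3)\big)=o(f^{1/2})\qquad\text{as }f\to0 .$$

If the level surfaces were macroscopically flat, we could use thin cells in Lemma 3.5. Flatness would follow from strict convexity of the surface tension, which to our knowledge is open for surfaces; for planar paths with exponential weights see [18]. We avoid the issue by passing to a tilted direction in which flatness is automatic.

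By (3.1) and convexity, the functions $\sigma_N$ are uniformly Lipschitz. Choose $\mathcal N$ so that they converge locally uniformly along $\mathcal N$ to a function $\sigma$. All limits in $N$ below are taken along $\mathcal N$. By symmetry and convexity, $\sigma(G)\ge\sigma(e_3)|G_3|$ for all $G\in\mathbb R^3$. The set

$$\mathcal F=\{q\in\mathbb R^2:\sigma(q,1)=\sigma(e_3)\}$$

is compact and contains $0$. Fix $p\in\mathcal F$ of maximal Euclidean norm, possibly $p=0$, and let $n=(p,1)$. Then $|n|_1\le b/a$. Since $e_3$ is the midpoint of $(p,1)$ and $(-p,1)$,

$$\sigma_{N,f}(e_3)\le\sigma_{N,f}(n),\qquad\text{while}\qquad\sigma_N(n)-\sigma_N(e_3)\to0 .\tag{4.1}$$

It therefore suffices to estimate the cost in direction $n$.

For an integer $\ell<N$, let $S\psi(y)$ be the average of $\psi$ over the cube $R_y=y+\{0,\dots,\ell-1\}^3$. The operator $S$ commutes with $\nabla$, and

$$\|\nabla S\psi\|\le C\|\psi\|/\ell,\qquad\|\psi-S\psi\|\le C\ell\,\|\nabla\psi\| .\tag{4.2}$$

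LEMMA 4.2. *For every nonrandom $g$, we have $\Psi_{6b/\ell}(g)\ge\langle\sigma_N(n+\nabla Sg)\rangle$.*

PROOF. Call $J:T\to\mathbb R^3$ *admissible* if $|J_i(x)|\le t(x,i)$ for all $x,i$, and let $\operatorname{div}J(x)=\sum_i(J_i(x)-J_i(x-e_i))$. By linear programming duality, for $m\in\mathbb R^3$,

$$\min_\varphi\mathcal E_m(\varphi)=\max\{m\cdot\langle J\rangle:J\text{ admissible},\ \operatorname{div}J=0\}.$$

Choose a maximizer measurably. For each $z\in T$, apply this choice to the weights translated by $z$ and translate the result back; then average over $z$. We obtain an admissible, divergence-free field $J^m$ whose mean $\xi(m)=EJ^m(x)$ does not depend on $x$ and satisfies $m\cdot\xi(m)=\sigma_N(m)$.

Let $m_y=n+\nabla Sg(y)$, which is nonrandom, and set

$$J(x)=\ell^{-3}\sum_{y:\,x\in R_y}J^{m_y}(x).$$

This field is admissible. For each $i$, at most $2\ell^2$ cubes contain exactly one of $x$ and $x-e_i$, so $|\operatorname{div}J|\le6b/\ell$. Summation by parts gives, for every $\varphi$,

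$$\mathcal E_n(\varphi)\ge\langle J\cdot(n+\nabla\varphi)\rangle\ge\langle J\cdot(n+\nabla g)\rangle-\frac{6b}\ell\langle|\varphi-g|\rangle .$$

Finally, $E\langle J\cdot(n+\nabla g)\rangle=N^{-3}\sum_y\xi(m_y)\cdot m_y=\langle\sigma_N(n+\nabla Sg)\rangle$. $\square$

Now let $0<f\le1/2$, $\varphi=\varphi_f$ and $\ell=\lceil f^{-1/3}\rceil$. Define

$$G=n+\nabla S\varphi,\qquad\theta_{N,f}=\|G-G_3n\| .$$

By Lemma 3.2 we have $\|G\|\le C$, and $\langle G\rangle=n$ by periodicity.

LEMMA 4.3. *We have $\lim_{f\to0}\limsup_N\theta_{N,f}=0$.*

PROOF. Let $r=\lceil f^{-1/4}\rceil$. Let $g$ be the coarse version of $\varphi$ with $\rho=1$ and with boxes of sides between $r$ and $2r$. By (3.4), (3.5), Lemma 3.2 and Theorem 3.1,

$$\|\varphi-g\|\le Cr,\qquad hM\le Cf^{1/4}\log(1/f),\qquad E\mathcal E_n(\varphi)\le\sigma_N(n)+Cf^{1/2}.$$

Apply Lemma 4.2, and then Lemma 3.4 with penalty $6b/\ell$. By (4.2), replacing $\nabla Sg$ with $\nabla S\varphi$ produces an error of at most $Cr/\ell$. Thus

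$$E\langle\sigma_N(G)\rangle\le\sigma_N(n)+Cf^{1/12}.\tag{4.3}$$

For $y=(\bar y,y_3)\in\mathbb R^3$, let

$$X(y)=\sigma(y)-\sigma(e_3)y_3\ge0,\qquad Y(y)=|p|^2y_3-p\cdot\bar y .$$

The function $Y$ is linear and $Y(n)=0$, so $\langle Y(G)\rangle=0$. Since $\sigma_N\to\sigma$ uniformly on the unit sphere and $\|G\|\le C$, (4.3) gives

$$\limsup_NE\langle X(G)\rangle\le Cf^{1/12}.$$

Fix $\varepsilon>0$. If $y\ne0$ and $X(y)=0$, then $y=\lambda(q,1)$ with $\lambda>0$ and $q\in\mathcal F$. Since $|q|\le|p|$, we have $\lambda|q-p|^2\le2Y(y)$. Hence

$$|y-y_3n|=\lambda|q-p|\le\frac\varepsilon2|y|+\frac{Y(y)}\varepsilon .$$

The continuous function $|y-y_3n|-\varepsilon|y|-Y(y)/\varepsilon$ is therefore negative at every point of the unit sphere where $X$ vanishes. By compactness and homogeneity, there is $C_\varepsilon$ such that

$$|y-y_3n|\le\varepsilon|y|+\varepsilon^{-1}Y(y)+C_\varepsilon X(y)\qquad\text{for all }y\in\mathbb R^3 .$$

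Substituting $G$ and averaging, we get $\limsup_N\theta_{N,f}\le C\varepsilon+CC_\varepsilon f^{1/12}$. Let $f\to0$ and then $\varepsilon\to0$. $\square$

PROOF OF THEOREM 4.1. Fix $0<\eta<1$, and let $L=\lceil(\eta f)^{-1/2}\rceil$ and $L'=\lceil\eta L\rceil$. For large $N$, partition $(\mathbb Z/N\mathbb Z)^2$ into rectangles with sides between $L$ and $2L$. Over each rectangle, let $\bar y$ be the position of $\bar x$ relative to a corner. Form cells by restricting $x_3+\lfloor p\cdot\bar y\rfloor\in\mathbb Z/N\mathbb Z$ to the intervals of a partition with lengths between $L'$ and $2L'$. This partition of $T$ is $(\omega,K)$-regular with

$$\omega=L^2L',\qquad K=\{z\in\mathbb Z^3:|\bar z|_\infty\le2L,\ |n\cdot z|\le2L'+1\},\qquad|K|\le C\omega .$$

Let $z\in K$ and $k=\lceil L/\sqrt\ell\,\rceil$. Write $z=z_1+\dots+z_k$ with $z_j\in\mathbb Z^3$ and $|z_j-z/k|_\infty\le1$, so that $|z_j|\le C\sqrt\ell$. By (4.2), the second differences of $S\varphi$ have norm at most $C/\ell$. Summing along a shortest lattice path from $0$ to $z_j$ gives

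$$\|S\varphi(\cdot+z_j)-S\varphi-z_j\cdot\nabla S\varphi\|\le C|z_j|^2/\ell\le C .$$

Moreover,

$$z_j\cdot\nabla S\varphi=z_j\cdot(G-G_3n)+(G_3-1)\,z_j\cdot n,$$

and this has norm at most $C(\sqrt\ell\,\theta_{N,f}+L'/k+1)$. Sum over $j$, and use (4.2) to pass from $S\varphi$ to $\varphi$:

$$D(z)\le C\big(\ell+L/\sqrt\ell+L\theta_{N,f}+L'\big).$$

For fixed $\eta$, the first three terms are $o(L)$ when $N\to\infty$ and then $f\to0$, by Lemma 4.3. Both $L'$ and $1/(f^2\omega)$ are at most $C\eta^{1/2}f^{-1/2}$ for small $f$. Lemma 3.5 therefore yields

$$\limsup_{f\to0}\ f^{1/2}\limsup_Nw_{N,f}(n)\le C\eta^{1/2}.$$

Since $\eta$ is arbitrary, the left side is $0$. We also have the integrable bound $w_{N,s}(n)\le Cs^{-1/2}$, uniformly in $N$. By (3.2) and Fatou's lemma,

$$\limsup_N\big(\sigma_{N,f}(n)-\sigma_N(n)\big)=o(f^{1/2}).$$

Together with (4.1), this proves the theorem. $\square$

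**5. Proof of Theorem 1.4.** We now take $n=e_d$ and $V\equiv0$. The first step is to show that

$$\limsup_N\sigma_N(e_d)\le\nu .\tag{5.1}$$

Fix $M$ and let $N$ be large. Represent the layers of $T$ by $-M\le x_d<N-M$, and build a set $A$ from minimal interfaces in horizontal translates of $B_M$, as for (2.1). On these layers let $\varphi(x)=N\mathbf 1_{\{x\notin A\}}-x_d$. The function $x_d+\varphi$ has no jump between the top layer and the next period. Hence $N^{d-1}\mathcal E_{e_d}(\varphi)$ is the energy of $A$, and

$$\limsup_N\sigma_N(e_d)\le\frac{E\tau_M(0,0)}{M^{d-1}}+\frac CM .$$

This proves (5.1).

Next we turn the confined minimizer into an interface with many contacts. Fix $0<f\le1$ and let $w=w_{N,f}(e_d)$, which is bounded in $N$ by Theorem 3.1. Let $\psi$ be $\varphi_f$ truncated at $\pm\sqrt N$. On an edge affected by the truncation,

$$|n_i+\nabla_i\psi|\le2|n_i|+|n_i+\nabla_i\varphi_f| .$$

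By Markov's inequality,

$$E\mathcal E_{e_d}(\psi)\le\sigma_{N,f}(e_d)+Cw/\sqrt N,\qquad\|\psi\|\le w .\tag{5.2}$$

Extend $\psi$ and the weights periodically to $\mathbb Z^d$. Let

$$\Gamma=\{1,\dots,N\}^{d-1}\times\mathbb Z,\qquad A_s=\{x_d+\psi(x)\le s\},\qquad H_s=\{x_d\le s\}.$$

Let $W_s$ be the total weight of the edges $(x,i)$ with $x\in\Gamma$ that have exactly one endpoint in $A_s$. By the coarea formula and periodicity,

$$\frac1N\int_0^NW_s\,ds=N^{d-1}\mathcal E_{e_d}(\psi),\qquad\frac1N\int_0^N|(A_s\triangle H_s)\cap\Gamma|\,ds=N^{d-1}\langle|\psi|\rangle .\tag{5.3}$$

Let $m=\lceil2w\rceil$. For $|j|\le m$, let $L_{s,j}$ be the number of columns of $\Gamma$ in which the edge from height $\lfloor s\rfloor+j$ to height $\lfloor s\rfloor+j+1$ has exactly one endpoint in $A_s$. A column counted by none of the $L_{s,j}$ contains at least $m+1$ sites of $A_s\triangle H_s$. By (5.2) and (5.3), the expected fraction of such columns, averaged over $s$, is at most $w/(m+1)\le1/2$. Therefore

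$$\frac1{2m+1}\sum_{|j|\le m}\frac1N\int_0^NEL_{s,j}\,ds\ge\frac{N^{d-1}}{8w+6}.\tag{5.4}$$

Fix $s$ and $j$, and put $k=\lfloor s\rfloor+j$. Translate the box $B_N$ and the defect plane by $ke_d$. For large $N$, the set

$$(A_s\cap\Gamma)\cup(\{x_d\le k\}\setminus\Gamma)$$

is an interface for this box. Its boundary edges with both endpoints in $\Gamma$ lie in the window $|x_d-s|\le\sqrt N+1$. The edges of $\Gamma$ in this window correspond to distinct edges of $T$. Keeping their weights and resampling all others thus gives an i.i.d. environment on $\mathbb Z^d$. There are at most $CN^{d-3/2}$ further boundary edges, along the sides of $\Gamma$. Hence

$$E\tau_N(u,0)\le EW_s-u\,EL_{s,j}+CN^{d-3/2}.$$

Let $u>0$, average over $s$ and $j$, and use (5.1)–(5.4) and Theorem 3.1. Along any infinite set of values of $N$, we obtain

$$\nu(u,0)\le\nu+\limsup_N\big(\sigma_{N,f}(e_d)-\sigma_N(e_d)\big)-c\,u\,f^{2/(d+1)} .\tag{5.5}$$

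If $d=3$, use the set $\mathcal N$ of Theorem 4.1. The middle term is then $o(f^{1/2})$, so $\nu(u,0)<\nu$ on taking $f$ small.

If $d\ge4$, the middle term is at most $Cf^{(d-1)/(d+1)}$. For $u\le1$, choose $f$ so that $f^{(d-3)/(d+1)}$ is a sufficiently small constant times $u$. Then (5.5) gives $\nu-\nu(u,0)\ge cu^{(d-1)/(d-3)}$. Larger $u$ are covered by monotonicity.

In both cases $u_c^d\le0$, and Proposition 2.1 gives $u_c^d\ge0$. $\square$

**6. Proof of Theorem 1.5.** Constants may now depend on $\mu$ and on the law of $V_e$. The function $s\mapsto E\tau_N(u,sV)$ is concave, and by Jensen's inequality it is maximal at $s=0$. It is therefore nonincreasing for $s\ge0$. Replacing $V$ with a small multiple of itself, we may assume $|V_e|\le(b-a)/4$.

We first show that a contact can be removed by a bounded change in the medium. As in [4], the point is that the interface has two local alternatives, here one layer up and one layer down. For $e\in P$ with horizontal position $\bar x_0$, let

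$$\Lambda_r=\{\bar x:|\bar x-\bar x_0|_\infty\le r\},\qquad\kappa=(b-a)/2 .$$

LEMMA 6.1. *There exists $R=R(d,a,b)$ with the following property. Suppose that $\Lambda_R\times\{0,1\}\subset B_N$. Suppose also that, among the edges touching this set, those in $P$ have weight at least $a+\kappa$ and all others have weight $a$. Then no minimal interface $A$ has $e\in\partial A$.*

PROOF. Let $A$ be minimal, and let $A_0,A_1\subset\mathbb Z^{d-1}$ be its sections at heights $0$ and $1$. Put $m(r)=|(A_0\triangle A_1)\cap\Lambda_r|$. If $e\in\partial A$, then $m(0)=1$. For $1\le r\le R$, form $A'$ by replacing $A_0$ with $A_1$ inside $\Lambda_r$, and form $A''$ by replacing $A_1$ with $A_0$ inside $\Lambda_r$.

In each of $A'$ and $A''$, the vertical edges change the energy by at most $-\kappa m(r)$. Indeed, each altered site removes a contact and adds at most one vertical edge of weight $a$. The changes due to horizontal edges cancel in the sum for $A'$ and $A''$, except at edges leaving $\Lambda_r$ from a point of $A_0\triangle A_1$. These contribute at most $4da\,(m(r)-m(r-1))$. Since $A$ is minimal,

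$$2\kappa\,m(r)\le4da\,\big(m(r)-m(r-1)\big).$$

Thus $m(R)\ge(1+\kappa/2da)^R$. For large $R$ this contradicts $m(R)\le(2R+1)^{d-1}$. $\square$

Let $|u|\le(b-a)/4$ and $1/2\le s\le1$, and consider the noise $sV$. Let $A$ be the first minimal interface in some fixed ordering. We claim that there is $c_0\in(0,b-a]$, independent of $u,s,N$, such that

$$E\sum_{e\in\partial A\cap P}V_e\ge c_0\,EL_N-CN^{d-2}.\tag{6.1}$$

Fix $e\in P$ touching $B_N$. Compare the best interface that uses $e$ with the best one that does not. This gives a threshold $\Theta$, not depending on $t_e$ or $V_e$, such that $e\in\partial A$ if $t_e-sV_e<\Theta$, and $e\notin\partial A$ if $t_e-sV_e>\Theta$. The threshold is $1$-Lipschitz in each of the other variables $t_{e'}$.

Condition on everything except $t_e$ and $V_e$, and let $q(v)$ be the probability that $e\in\partial A$ when $V_e=v$. Then

$$\mu\big((-\infty,\Theta+sv)\big)\le q(v)\le\mu\big((-\infty,\Theta+sv]\big).$$

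In particular, $q$ is nondecreasing. With $V'$ an independent copy of $V_e$,

$$E[V_e\,q(V_e)]=\tfrac12E\big[(V_e-V')(q(V_e)-q(V'))\big]\ge0 .\tag{6.2}$$

Choose $v_0>0$ such that $\{V_e\ge v_0\}$ and $\{V_e\le-v_0\}$ both have positive probability, and let $\gamma=v_0/8$. We use two lower bounds.

(i) Suppose $\Theta\in[a-2\gamma,b+2\gamma]$. Then $q(v_0)-q(-v_0)\ge\mu((\Theta-4\gamma,\Theta+4\gamma))\ge c$, because $\mu$ has support $[a,b]$. By (6.2), $E[V_eq(V_e)]\ge c$.

(ii) Suppose $\Theta<a-\gamma$. Then $q(v)=0$ unless $v>\gamma$, so $E[V_eq(V_e)]\ge\gamma\,E[q(V_e)]$.

Now assume that $\Lambda_R\times\{0,1\}\subset B_N$, and let $\mathcal U$ be the set of edges other than $e$ that touch this set. Condition on the variables $V_{e'}$ with $e'\ne e$, and on the variables $t_{e'}$ with $e'\notin\mathcal U\cup\{e\}$. Then $\Theta$ is a continuous function on $[a,b]^{\mathcal U}$.

Take $t_{e'}=b$ on $\mathcal U\cap P$ and $t_{e'}=a$ on $\mathcal U\setminus P$, and give $e$ the weight $b-u$. The hypotheses of Lemma 6.1 hold, so $\Theta\le b$ at this point. If $\Theta<a-\gamma$ throughout $[a,b]^{\mathcal U}$, then (ii) always applies. Otherwise $\Theta\in[a-\gamma,b]$ at some point, by connectedness. The Lipschitz bound and the support assumption then show that (i) applies with conditional probability at least $c$, while (6.2) holds in all cases. Either way,

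$$E\big[V_e\mathbf 1_{\{e\in\partial A\}}\big]\ge c_0\,E\big[\mathbf 1_{\{e\in\partial A\}}\big].$$

For the remaining $O(N^{d-2})$ edges of $P$ near the sides of $B_N$, the left side is nonnegative by (6.2). Summing over $e$ proves (6.1).

To conclude, we trade attraction for noise. Let

$$u(s)=\frac{c_0}4-c_0\Big(s-\frac12\Big),\qquad\frac12\le s\le1 .$$

The function $s\mapsto E\tau_N(u(s),sV)$ is concave. Using the minimal interface at $s$ as a competitor, we see that its right derivative is at most

$$c_0\,EL_N-E\sum_{e\in\partial A\cap P}V_e\le CN^{d-2}.$$

Integrate, divide by $N^{d-1}$ and let $N\to\infty$. By monotonicity in the strength of the noise and Theorem 1.4,

$$\nu(-c_0/4,V)\le\nu(c_0/4,V/2)\le\nu(c_0/4,0)<\nu .$$

Hence $u_c^q\le-c_0/4<0$, and $u_c^q>-\infty$ by Proposition 2.1. $\square$
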